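\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{LE}{Lemma}
\newtheorem{THM}{Theorem}
\newtheorem{PR}{Proposition}
\newtheorem{CO}{Corollary}
\newtheorem{EX}{Example}
\newcommand{\pf}{\medskip\noindent{\sc Proof: }}
\newcommand{\qed}{$\Box$\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\longrightarrow}

\title{Oriented Quantum Algebras and the HOMFLY-PT Series of Fibered Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \cite{P1,EGG} it was conjectured that the large color expansions of the $sl_N$ invariants of a knot, colored by symmetric powers, all come from one series $F_K(x,a,q)$ on setting $a=q^N$. Such a series has been found only for special knots.

We construct it for every fibered knot and show that it has the conjectured specializations, recursion and symmetry. The proof takes place at negative $N$, where the invariants are Links--Gould polynomials. Sliding tangles around the open book yields a first order $q$-difference equation which is the same for all $N$.
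\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

In \cite{GM} Gukov and Manolescu proposed that the Melvin--Morton--Rozansky expansion of the colored Jones polynomials of a knot $K$ can be resummed to a series in $x$ and $q$ with integer coefficients. Park \cite[Section 4]{P1} considered the analogous series for the symmetric powers of the vector representation of $sl_N$, and conjectured that they are the values at $a=q^N$ of a single series $F_K(x,a,q)$ with a Weyl symmetry. In the form given to it by Ekholm, Gruen, Gukov, Kucharski, Park and Su{\l}kowski \cite{EGG}, the conjecture asks that $F_K$ satisfy the recursion of the colored HOMFLY-PT polynomials, that it reduce to the Alexander polynomial $\Delta(x)$ at $a=1$ and to $1$ at $a=q$, and that $F_K(x,q^N,q)$ tend to $\Delta(x)^{1-N}$ as $q\to 1$.

This paper proves the conjecture for all fibered knots; see Theorem \ref{Main} of Section \ref{secSeries}. Apart from a monomial factor, $F_K$ is a power series in $x$ whose coefficients are Laurent polynomials in $a$, and at $a=q^N$ these coefficients lie in $\Z[q^{\pm1}]$ for every integer $N$. We also show that $F_K(qx,a,q)/F_K(x,a,q)$ has coefficients in $\Z[a^{\pm1},q^{\pm1}]$. We do not settle the conjecture for knots which are not fibered. A statement of our form needs some hypothesis on $K$, since it forces $\Delta$ to be monic.

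Formulas for $F_K(x,a,q)$ were obtained before case by case, from known recursions or quiver presentations, for knots such as the $(2,2p+1)$ torus knots and the figure eight knot \cite{EGG,EGG2}. For fixed $N$ the series was constructed for torus knots in \cite{P1} and for positive braid knots in \cite{Gr}. For $N=2$ it was constructed for homogeneous braid knots in \cite{P2} and for fibered knots with at most $12$ crossings in \cite{OSSS}; see also \cite{P3}. Our main task is to control the dependence on $N$.

Kauffman and Radford \cite{KR} compute invariants by sliding beads along a diagram, and they obtain the HOMFLY-PT polynomial at $a=q^N$, for $N$ of either sign, from triangular oriented quantum algebra structures on matrix algebras. When $N\leq 0$ we use the vector representation of quantum $gl(1|1-N)$, which has the same braiding as one of these structures. Its symmetric powers have bounded dimension, and then no resummation is needed. The large color invariant is a Links--Gould polynomial, as shown in \cite{QS}. We prove that for a fibered knot all these polynomials satisfy one difference equation, and then we interpolate to positive $N$.

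Several ideas are borrowed. Lemma \ref{States} is the composition formula of Jaeger \cite{J}, which Turaev \cite{T} carried over to surfaces. Lemmas \ref{Band} and \ref{Bound} adapt the genus bounds of \cite{KoT,LV}. Lemma \ref{Rotate} is modeled on the derivation of the $q$KZ equation in \cite{FR}, and its use modulo $x$ on the treatment of graded traces in \cite{KMP}.

Throughout $q=s^2$, $a=\alpha^2$, $x=t^2$ and $z=s-s^{-1}$. Knots lie in $S^3$, tangles are oriented and framed, and $\Delta$ is normalized by $\Delta(x)=\Delta(x^{-1})$ and $\Delta(1)=1$.

\section{Preliminaries}\label{secPre}

We use the framed HOMFLY-PT relations. A positive crossing minus a negative crossing is $z$ times their oriented smoothing, a positive curl has the value $\alpha$, and a disjoint circle has the value $(\alpha-\alpha^{-1})/z$. Cut a knot $K$ open to a $1$--$1$ tangle with framing zero and take $r\geq0$ parallel copies. The result acts by a scalar $P_r(a,q)$ on the symmetrizer of the Hecke algebra, the idempotent on which positive crossings act as $s$. We need four known facts.
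\begin{enumerate}
\item[(p.1)] $P_r\in\Z[a^{\pm1},q^{\pm1}]$, $P_0=1$ and $P_r(q,q)=1$; see \cite{Mor,Zhu}.
\item[(p.2)] For $N\geq1$ the $gl_N$ weight system of the Kontsevich integral of $K$, normalized to be $1$ for the unknot, acts on the $r^{th}$ symmetric power by $P_r(e^{Nh},e^h)$; see \cite[Chapter XX]{Kas}.
\item[(p.3)] $P_r(1,q)=\Delta(q^r)$; see \cite{V,QS}.
\item[(p.4)] The coefficient of $h^d$ in $P_r(e^{2h},e^h)$ is a polynomial in $r$ of degree at most $d$, and the terms in $r^dh^d$ add up to $1/\Delta(e^{rh})$; see \cite{BG}.
\end{enumerate}

\begin{LE}\label{Degrees}
There are polynomials $p_d\in\Q[r,N]$ such that
$$
\log P_r(e^{Nh},e^h)=\sum_{d\geq2}p_d(r,N)h^d
$$
for all $r\geq0$ and $N\in\Z$. The degree of $p_d$ in $r$ is at most $d$, its total degree is at most $d+1$, and $p_d(r,N)=p_d(-N-r,N)$.
\end{LE}

\pf
For fixed $r$ the coefficients on the left are polynomials in $N$, so we may assume $N\geq1$. The logarithm of the normalized Kontsevich integral is a linear combination of connected Jacobi diagrams with symmetrized legs \cite{BN}. There is no term of degree one since the framing is zero, and trees of higher degree vanish by antisymmetry. Thus a diagram of degree $d$ which occurs has $j$ legs, where $1\leq j\leq d$, and has first Betti number $d+1-j$.

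The $gl_N$ weight of the diagram is a signed sum over its thickenings to a surface. At most $d+1-j$ boundary circles carry no leg, and each of these contributes $N$. The legs contribute a product of $j$ matrix units whose row and column indices are summed in pairs. Represent the matrix units by the operators $\xi_i\partial_{i'}$ on polynomials in $\xi_1,\ldots,\xi_N$, and put the product in normal order. A term with $m$ contractions is $N^{m'}{\sf e}({\sf e}-1)\cdots({\sf e}-j+m+1)$, where $m'\leq m$ and ${\sf e}=\sum\xi_i\partial_i$. Since ${\sf e}$ acts on the $r^{th}$ symmetric power as $r$, the degree bounds follow.

Every leg is attached to a trivalent vertex, so the weight lies in $U(sl_N)$. The automorphism $\xi_i\mapsto\partial_i$, $\partial_i\mapsto-\xi_i$ acts on $sl_N$ as minus the transpose. This preserves the trace form and therefore fixes the weight. It sends ${\sf e}$ to $-N-{\sf e}$, which gives the symmetry.
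\qed

By the lemma we may set $u=rh$ and collect terms to obtain
\begin{equation}\label{EqR}
\log P_r(e^{Nh},e^h)=\sum_{k\geq0}R_k(u,N)h^k,\qquad \deg_N R_k\leq k+1,
\end{equation}
where $R_k\in\Q[[u]][N]$. By (p.1) every $R_k$ vanishes at $N=1$, and by (p.3) those with $k\geq1$ vanish at $N=0$. Since $R_0$ is linear in $N$, fact (p.4) gives $R_0=(1-N)\log\Delta(e^u)$.

\section{Oriented Quantum Algebras and Links--Gould Polynomials}\label{secLG}

In this section $M\geq1$, $N=1-M$ and $\alpha=s^N$. Let $V$ be the superspace with an even basis vector $v_0$ and odd basis vectors $v_1,\ldots,v_M$. Define $c$ on $V\ot V$ by
\begin{equation}\label{Eqc}
\begin{array}{ll}
c(v_0\ot v_0)=s\,v_0\ot v_0, & c(v_j\ot v_j)=-s^{-1}v_j\ot v_j,\\[1mm]
c(v_i\ot v_j)=\pm v_j\ot v_i,\quad & c(v_j\ot v_i)=\pm v_i\ot v_j+z\,v_j\ot v_i
\end{array}
\end{equation}
for $0\leq i<j\leq M$, the sign being negative when $i>0$. This is the braiding of one of the oriented quantum algebra structures on a matrix algebra found in \cite[Section 5]{KR}. It is also the braiding of the vector representation of $U=U_s(gl(1|M))$.

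We work over $\Bbbk=\Q(r)((h))$, where $r$ is an indeterminate, $s=e^{h/2}$ and $t=s^r$. Note that $s$ and $t$ are algebraically independent. Let $\epsilon_i$ be the weight of $v_i$. These weights are orthogonal, with $(\epsilon_0,\epsilon_0)=1$ and $(\epsilon_j,\epsilon_j)=-1$ for $j>0$. The {\em charge} of a weight vector is the coefficient of $\epsilon_0$ in its weight. We recall the following from \cite{KhT,Zh,QS}.
\begin{enumerate}
\item[(u.1)] The finite-dimensional weight modules of $U$ form a ribbon category $\cC$, in which $V$ satisfies the HOMFLY-PT relations. The beads at a crossing are given by $\rho^{\pm1}$, where $\rho$ is the Cartan term $s^{({\rm wt},{\rm wt})}$ times a product, over the positive roots $\beta$, of quantum exponentials of the elements $\pm s^{n_\beta}zE_\beta\ot F_\beta$, with $n_\beta\in\Z$. The first tensorand is the bead on the overcrossing line and raises weights. The second is the bead on the undercrossing line and lowers them.
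\item[(u.2)] The Cartan part and the even root vectors generate a Hopf subalgebra $U_0$, over which $U$ is free of rank $4^M$. The finite-dimensional weight modules of $U_0$ form a ribbon category $\cC_0$. As a $U_0$-module $V$ is the sum of the simple modules $V_1=\Bbbk v_0$ and $V_2=\Bbbk v_1+\cdots+\Bbbk v_M$. Its braiding in $\cC_0$ is (\ref{Eqc}) with the term $z\,v_j\ot v_i$ omitted when $i=0$. The modules $V_1$ and $V_2$ satisfy the HOMFLY-PT relations with $\alpha$ replaced by $s$ and $\alpha/s$ respectively.
\item[(u.3)] For an integer $r\geq M$ the image $S^rV$ of the symmetrizer has a basis of weight vectors $v_0^{r-|S|}v_S$, where $S\subseteq\{1,\ldots,M\}$. Each Chevalley generator replaces a factor $v_i$ by $v_{i\pm1}$ with a coefficient $\pm s^mt^n$, where $m,n$ do not depend on $r$. The odd lowering generator $F_0$ has the additional coefficient $(ts^{-|S|}-t^{-1}s^{|S|})/z$.
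\end{enumerate}

The formulas of (u.3) define a module $W$ of dimension $2^M$ when $r$ is an indeterminate. Let $w=v_0^r$ be its highest weight vector and let $w^*$ be the corresponding dual basis vector. The lowering operators generate $W$ from $w$, and the raising operators generate $W^*$ from $w^*$.

Root vectors square to zero on $V$ and $W$, and $F_0$ occurs at most once in $F_\beta$. Thus the matrices of $\rho^{\pm1}$ on these modules have entries in $\Z[s^{\pm1},t^{\pm1}]$, apart from an overall factor $s^{\pm r^2}$ on $W\ot W$. The same holds for the local extrema. The factors $s^{\pm r^2}$ cancel in a diagram of writhe zero. Hence the $1$--$1$ tangle $K$ acts on $W$ by a scalar $L_N\in\Z[s^{\pm1},t^{\pm1}]$, a Links--Gould polynomial.

For integers $r\geq M$ the value of $L_N$ at $t=s^r$ is $P_r(q^N,q)$, which is even in $s$. Taking $r$ of both parities we see that $L_N=L_N(x,q)\in\Z[x^{\pm1},q^{\pm1}]$.

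\begin{PR}\label{LGMMR}
Let $K$ be any knot and put $x=e^u$.
\begin{enumerate}
\item[{\rm a)}] If $N\leq0$ then $L_N(e^u,e^h)=\exp\sum_kR_k(u,N)h^k$. In particular $L_N(x,1)=\Delta(x)^{1-N}$, and $L_N(q^r,q)=P_r(q^N,q)$ for all $r\geq0$.
\item[{\rm b)}] If $k\geq1$ then $R_k\in\Q[x^{\pm1},\Delta(x)^{-1}][N]$.
\end{enumerate}
\end{PR}

\pf
The two sides of the first equation lie in $\Q[[u,h]]$ and agree on setting $u=rh$ for every integer $r\geq M$. Hence they are equal, and part a) follows. Part a) shows that $R_k$ lies in $\Q[x^{\pm1},\Delta^{-1}]$ for each $N\leq0$. By (\ref{EqR}) it is recovered from $k+2$ of these values by Lagrange interpolation.
\qed

Part b) is a case of the rationality theorem of \cite{Roz,GK}. From now on we regard $R_k$ as a function of $x$ and $N$. For $N\in\Z$ we set
$$
J_N(x,h)=\Delta(x)^{1-N}\exp\sum_{k\geq1}R_k(x,N)h^k\;\in\;\Q[x^{\pm1},\Delta^{-1}][[h]].
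$$
This series is characterized by $J_N(e^{rh},h)=P_r(e^{Nh},e^h)$ for all $r\geq0$. For $N\geq2$ it is the {\em Melvin--Morton--Rozansky expansion} for the symmetric powers of $sl_N$, which is the object to be resummed.

Next we compare $\cC$ with $\cC_0$. A {\em labeled diagram} is one whose components are labeled $1$ or $2$. A planar labeled diagram is evaluated in $\cC_0$ with the colors $V_1,V_2$. We regard the result as a map between tensor products of $V$ and $V^*$ by extending it by zero on the other summands. A {\em monomial} will mean an expression $\pm s^m\alpha^n$ in which the sign and the exponents do not depend on $M$.

A {\em state} $\sigma$ of an unlabeled diagram $T$ assigns $1$ or $2$ to each edge, the edges being the pieces into which the crossings divide $T$. At each crossing one of two things must happen as we follow the orientations. Either both lines keep their labels, or the overcrossing line changes from $2$ to $1$ and the undercrossing line from $1$ to $2$. In the second case we speak of an {\em exchange}. Let $|\sigma|$ be the number of exchanges. Smoothing them gives a labeled diagram $T_\sigma$.

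\begin{LE}\label{States}
Let $T$ be a planar tangle diagram colored by $V$. Then $T=\sum_\sigma\mu_\sigma z^{|\sigma|}T_\sigma$ as linear maps, where $\sigma$ runs over the states of $T$ and the $\mu_\sigma$ are monomials.
\end{LE}

\pf
We may assume that all crossings point upward. At a crossing the assertion is read from (\ref{Eqc}) and $c^{-1}=c-z$. Two of the four local extrema are the same in $\cC$ and $\cC_0$. The other two involve the pivotal elements, whose ratio commutes with $U_0$ and so acts on $V_i$ by a scalar $\omega_i$. Evaluating a positive curl on $V_1$ and on $V_2$ gives $\alpha=s\omega_1=(\alpha/s)\omega_2+z\omega_1$. Thus $\omega_1=\alpha/s$ and $\omega_2=1/s$, which are monomials.
\qed

We shall also need to know that $W\ot W^*$ does not depend on $t$.

\begin{LE}\label{Band}
There is a module $\Pi$ with integral weights, defined over $\Q(s)$, and an isomorphism $\Pi\la W\ot W^*$ defined over $\Q(s,t)$.
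\end{LE}

\pf
Let $\Pi=U\ot_{U_0}\Bbbk$. The vector $w\ot w^*$ is $U_0$-invariant and so determines a map $\Pi\la W\ot W^*$. Raising operators produce $w\ot W^*$ from this vector, and lowering operators then produce all of $W\ot W^*$. Both modules have dimension $4^M$.
\qed

\section{Invariants Associated with Tangles on a Fiber Surface}\label{secFiber}

From now on $K$ is a fibered knot of genus $g$. To a tangle drawn on a fiber we attach sequences of Laurent polynomials indexed by $M$. We then show that each such sequence is a multiple of the sequence of Links--Gould polynomials, by a factor which depends on $M$ only through $\alpha$.

\subsection{Sliding a Tangle Around the Binding}\label{secSlide}

Remove from $S^3$ a small ball about a point of $K$. What remains is a ball $\Omega$ in which $K$ runs from the bottom pole to the top pole. The pages $\Sigma_\theta\subseteq\Omega$ of the fibration, where $\theta$ is taken modulo $2\pi$, meet $\partial\Omega$ in meridians. We draw the meridian of $\Sigma_0$ on the right, that of $\Sigma=\Sigma_\pi$ on the left, and those with $0<\theta<\pi$ in front. There is a flow on $\Omega$ which fixes $K$, decreases $\theta$ at unit speed and rotates $\partial\Omega$ rigidly. Its time $2\pi$ map on $\Sigma$ is the monodromy $\varphi$.

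The {\em top edge} of $\Sigma$ is the part of its meridian just to the left of the top pole. By a {\em diagram on} $\Sigma$ we mean a tangle diagram $\Gamma$ drawn on $\Sigma$ with all ends on the top edge. The flow identifies $\Omega\setminus\Sigma_0$ with $(\Sigma\setminus K)\times(0,2\pi)$. Hence $\Gamma$ determines a tangle in $\Omega\setminus\Sigma_0$, in which overcrossing lines have the smaller $\theta$. We frame $\Gamma$ and $K$ by $\Sigma$, so that $K$ has framing zero.

Color $\Gamma$ by $V$ and $K$ by $W$. This gives a morphism $Z(\Gamma):W\la X_\Gamma\ot W$, where $X_\Gamma$ has a factor $V$ or $V^*$ for each end of $\Gamma$. Set
$$
\langle\Gamma\rangle=(1\ot w^*)Z(\Gamma)(w)\in X_\Gamma .
$$
This vector is $U_0$-invariant because $\Bbbk w$ is a one-dimensional summand of $W$ over $U_0$.

Attach a rectangle to $\Sigma$ above the top edge, and call the union $\Sigma^+$. A {\em closure} of $\Gamma$ is a labeled diagram $f$ in the rectangle whose ends match those of $\Gamma$. It gives each end of $\Gamma$ a label and hence a charge. The charge is $1$ for an upward end labeled $1$, it is $-1$ for a downward end labeled $1$, and it is $0$ otherwise. These charges add up to zero.

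Let $\tau(\Gamma,f)$ be the sequence whose $M^{th}$ entry is $f\langle\Gamma\rangle\in\Z[s^{\pm1},t^{\pm1}]$. For the empty diagram we obtain $\tau(\emptyset)=(L_{1-M})_{M\geq1}$. Let
$$
\Lambda=\Z[s^{\pm1},\alpha^{\pm1},\delta],\qquad\mbox{where}\quad\delta=(\alpha s^{-1}-\alpha^{-1}s)/z .
$$
The substitution $\alpha=s^{1-M}$ maps $\Lambda$ to $\Z[s^{\pm1}]$. Using it in the $M^{th}$ entry we let $\Lambda[x]$ act on sequences. Let $\cM$ be the $\Lambda[x]$-module spanned by all $\tau(\Gamma,f)$. We write $\doteq$ for equality up to a monomial.

\begin{LE}\label{Bound}
For each $M$ there is an integer $b$ such that the $M^{th}$ entry of every element of $\cM$ lies in $t^{-b}\Z[s^{\pm1}][t]$.
\end{LE}

\pf
Since $\Gamma$ misses $\Sigma_0$, we may shrink $\Sigma_0$ into itself, dragging $K$ along, until it is a thin strip along the right side of $\Omega$ with $2g$ thin bands attached. The two edges of a band form a single line colored $W\ot W^*$. We recolor this line by $\Pi$, inserting the isomorphism of Lemma \ref{Band} and its inverse at the two feet of the band. Then
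$$
Z(\Gamma)=(T\ot1_W)\circ C,\qquad C:W\la X\ot W,\qquad T:X\la X_\Gamma,
$$
where $X$ is a product of $4g$ factors $\Pi$ or $\Pi^*$. Here $C$ describes the strip, has entries in $\Q(s,t)$ and does not depend on $\Gamma$. The map $T$ is the invariant of the tangle formed by $\Gamma$ and the bands, and so has entries in $\Q(s)$. Therefore every $f\langle\Gamma\rangle$ is a $\Q(s)$-linear combination of the finitely many entries of $C$, and its order at $t=0$ is bounded below.
\qed

Suppose that $\Gamma=A\cup B$, where $B$ passes over $A$ wherever they cross and the ends of $B$ lie to the right of those of $A$. Let $\Gamma'$ consist of $A$ and $\varphi(B)$, where $\varphi(B)$ passes under $A$ and its ends are led under those of $A$ to the far left. A closure $f$ of $\Gamma$ gives a closure $f'$ of $\Gamma'$. To form it, lead the ends of $\varphi(B)$ up the left of $f$, across the top and down the right, to the points where $B$ was attached.

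\begin{LE}\label{Rotate}
Let $n$ be the total charge which $f$ gives to the ends of $B$. Then $\tau(\Gamma',f')\doteq x^n\tau(\Gamma,f)$.
\end{LE}

\pf
Let the flow carry $B$ from just in front of $A$, through $\Sigma_0$, to just behind $A$, where it has become $\varphi(B)$. It meets neither $A$ nor $K$. Meanwhile its ends pass over the top end of $K$ and return under it, and they make one positive full twist. We lead them on under the ends of $A$ and then slide their undercrossing portion down behind $\Omega$, which absorbs the full twist. Thus $\Gamma'\cup K$ is obtained from $\Gamma\cup K$ by leading the ends of $B$ to the right over the top end of $K$, down the right side of $\Omega$, to the left under the bottom end of $K$, and up the left side. With $X=X_B$ this says that
$$
Z(\Gamma')=(1{\ot}1{\ot}1{\ot}{\rm ev})(1{\ot}1{\ot}c_{X,W}{\ot}1)(1{\ot}Z(\Gamma){\ot}1)(c_{W,X}{\ot}1)(1_W{\ot}{\rm coev}),
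$$
where ${\rm coev}$ and ${\rm ev}$ create and remove $X\ot X^*$.

Each of the two new crossings puts a bead on $K$. The lower bead lies on an overcrossing line and slides off the bottom of $K$ onto $w$. The upper bead lies on an undercrossing line and slides off the top onto $w^*$. By (u.1) only the Cartan term survives in either case, and it multiplies a vector of $X$ of charge $n$ by $t^n$. Together the two beads contribute $x^n$.

What remains is $\langle\Gamma\rangle$ with the lines $X$ led around it in the plane. By Lemma \ref{States} we may evaluate this in $\cC_0$ at the cost of a monomial. When $f'$ is attached these lines encircle the whole diagram. Since $\langle\Gamma\rangle$ is a morphism of the ribbon category $\cC_0$ they may be pulled across the point at infinity, which leaves $f\langle\Gamma\rangle$.
\qed

\subsection{Reduction to the Empty Tangle}\label{secReduce}

We now compute in $\cM/x\cM$. The first step uses Lemma \ref{Rotate} together with the triangular form of $\rho$.

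\begin{LE}\label{Vanish}
Suppose that $\Gamma$ consists of disjoint embedded arcs and that $f$ gives different labels to the two ends of one of them. Then $\tau(\Gamma,f)\in x\cM$.
\end{LE}

\pf
Each arc has one upward and one downward end, so its total charge is nonzero exactly when its two labels differ. As the charges add up to zero, some arc $B$ has charge $-1$. Lead the ends of $B$ to the far right, over the other ends, and call the new diagram $\Gamma_1$. Then $\Gamma$ is isotopic to $\Gamma_1$ followed by a braid $T$, in which the overcrossing line at every crossing is one of the two lines of $B$.

Expand $T$ by Lemma \ref{States}. This writes $\tau(\Gamma,f)$ as a $\Lambda$-linear combination of elements $\tau(\Gamma_1,f\circ T_\sigma)$. At an exchange the overcrossing line has greater charge above the crossing than below, whichever way it is oriented. Hence each of these closures gives $B$ a charge $n\leq-1$. By Lemma \ref{Rotate} the corresponding term lies in $x^{-n}\cM$.
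\qed

View $\Sigma$ as a rectangle, whose upper side is the top edge, with $2g$ bands attached to its lower side. A {\em bundle} is a diagram on $\Sigma$ made of parallel copies of the cores of the bands, oriented in any way and continued vertically to the top edge. A labeled link diagram $D$ on $\Sigma^+$ is {\em standard} if it is the union of a bundle $\Gamma_0$ and a closure $f$ which gives the same label to the two ends of each arc. In this case $[D]$ denotes the class of $\tau(\Gamma_0,f)$ in $\cM/x\cM$.

Any diagram $\Gamma$ is isotopic on $\Sigma$ to a bundle followed by a planar diagram $T$. Expand $T$ by Lemma \ref{States} and discard the terms covered by Lemma \ref{Vanish}. We obtain
\begin{equation}\label{EqSum}
\tau(\Gamma,f)\equiv\sum_\sigma\mu_\sigma z^{|\sigma|}[D_\sigma]\pmod{x\cM}.
\end{equation}
Here $\sigma$ runs over the states of $\Gamma$ which agree with $f$ at the ends, the $\mu_\sigma$ are monomials, and $D_\sigma$ is the standard diagram to which the chosen isotopy carries $\Gamma_\sigma\cup f$.

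\begin{LE}\label{Isotopy}
Suppose that the standard diagrams $D$ and $D'$ represent isotopic labeled links in $S^3$, the knot $K$ and the framings being disregarded. Then $[D]\doteq[D']$.
\end{LE}

\pf
Let $G$ be a graph in the interior of $\Sigma_0$ of which $\Sigma_0$ is a regular neighborhood. Since $K$ is fibered, $S^3\setminus G$ is an open thickening of $\Sigma^+$.

Assume first that the isotopy misses $G$. By general position with respect to the cocores of the bands, $D$ and $D'$ are related by two kinds of move. The first kind is a planar isotopy or Reidemeister move in the closure, and this changes $[D]$ at most by a monomial. The second kind pushes one crossing or one local extremum through a band. Stop such a move halfway, when the diagram is $\Gamma\cup f$ and $\Gamma$ differs from a bundle only by this crossing or extremum. Every edge of $\Gamma$ reaches $f$, so the given labeling is the only state in (\ref{EqSum}). We may apply (\ref{EqSum}) by pushing the crossing or extremum out of either end of the band. Thus both $[D]$ and $[D']$ are monomial multiples of the class of $\tau(\Gamma,f)$.

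A generic isotopy in $S^3$ meets $G$ finitely often, each time pushing a short segment of the link through an interior point $p$ of an edge. It remains to treat one such passage. Since $\Sigma_0\setminus G$ is a collar of the circle $\partial\Sigma_0$, there is an embedded arc $B$ in $\Sigma_0$, with both ends on $\partial\Omega$ near the top pole, which crosses $G$ at $p$ and meets it nowhere else.

We prepare the link by isotopies in $S^3\setminus G$. Arrange that the segment is a piece of $B$, moved into the page $\Sigma_\varepsilon$ for a small $\varepsilon>0$, and that the rest of the link lies in pages with $\varepsilon<\theta<2\pi$. Lengthen the segment until it runs along the whole of $B$ and out of $\Omega$, letting the link double back at slightly larger $\theta$. Then push all crossings of the remainder, and a part of each of its closed components, into the rectangle above $\Sigma$. The link now has the form $\Gamma\cup f$, where $\Gamma=A\cup B$ is as in Lemma \ref{Rotate}, $A$ consists of disjoint embedded arcs, and $f$ gives both ends of each arc the label of its component.

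The isotopy from $\Gamma\cup f$ to $\Gamma'\cup f'$ in the proof of Lemma \ref{Rotate} meets $G$ only when $B$ passes through $p$. It therefore realizes the given passage. The charge of $B$ is zero, so $\tau(\Gamma,f)\doteq\tau(\Gamma',f')$. Now $B$ is the overcrossing line at every crossing of $\Gamma$. In a state its label can change only from $2$ to $1$, and it has the same label at both ends. Hence there are no exchanges, and (\ref{EqSum}) has a single term. The same holds for $\Gamma'$, where the label of $\varphi(B)$ can change only from $1$ to $2$. By the first case these two terms are monomial multiples of $[D]$ and $[D']$.
\qed

\begin{PR}\label{Cyclic}
$\cM=\Lambda\tau(\emptyset)+x\cM$.
\end{PR}

\pf
By (\ref{EqSum}) the classes $[D]$ span $\cM/x\cM$ over $\Lambda$. Every labeled link in $S^3$ has a standard diagram, and by Lemma \ref{Isotopy} the submodule $\Lambda[D]$ depends only on the link.

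Consider a crossing change in a labeled link in $S^3$. By general position we can choose standard diagrams $D_+$ and $D_-$ for which it takes place in the closure, where the relations of $\cC_0$ apply. If the two lines have different labels then $[D_+]=[D_-]$. If they have the same label then $[D_+]-[D_-]=z[D_0]$, where $D_0$ is the smoothing. Now take an ordinary planar diagram of the link, and use induction on the number of its crossings and then on the number of changes needed to make it descending. This shows that every $[D]$ is a $\Lambda$-linear combination of classes of unlinks. An unlink may be drawn in the closure, where each circle has the value $1$ or $\delta$.
\qed

\begin{THM}\label{FirstOrder}
Let $K$ be a fibered knot. Then there is a series $Y\in\Lambda[[x]]$ such that
$$
L_N(qx,q)=Y|_{\alpha=s^N}\;L_N(x,q)
$$
for all $N\leq0$.
\end{THM}

\pf
Let $\Gamma$ be the arc on $\Sigma$ which starts on the top edge, runs down along the meridian, and then follows $K$ back up to the top edge. Let $f$ be a single arc labeled $1$. The map $Z(\Gamma)$ comes from the $2$-cable of $K$, an endomorphism of $V\ot W$, by bending the lower end of $V$ upward. Thus, up to a monomial, $f\langle\Gamma\rangle$ is the eigenvalue of the cable on $v_0\ot w$. For an integer $r\geq M$ this vector generates $S^{r+1}V$, and the eigenvalue is $P_{r+1}(q^N,q)$. It follows that the sequence $m=(L_{1-M}(qx,q))_{M\geq1}$ belongs to $\cM$.

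Repeated use of Proposition \ref{Cyclic} gives $y_0,y_1,\ldots\in\Lambda$ such that
$$
m-(y_0+y_1x+\cdots+y_{n-1}x^{n-1})\tau(\emptyset)\in x^n\cM
$$
for all $n$. For fixed $M$ the $M^{th}$ entry of this difference tends to zero $t$-adically by Lemma \ref{Bound}. Hence $Y=\sum y_nx^n$ has the required property.
\qed

\section{The HOMFLY-PT Series of a Fibered Knot}\label{secSeries}

In this section we solve the equation of Theorem \ref{FirstOrder} and pass to positive $N$. Since $K$ is fibered, the lowest term of $\Delta(x)$ is $\eta x^{-g}$ with $\eta=\pm1$. We first determine the lowest term of $L_N$. That its coefficient is a unit when $N=-1$ was shown by another method in \cite{HLV}.

\begin{LE}\label{Unit}
Let $N\leq0$. Then $L_N=(\eta x^g)^{N-1}q^{e(N)}\Phi_N$, where $e(N)\in\Z$ and $\Phi_N\in\Z[q^{\pm1}][x]$ has constant term $1$.
\end{LE}

\pf
By Proposition \ref{LGMMR} we have $L_N(1,q)=1$. Write $L_N=\kappa x^d\Phi_N$, where $\kappa\in\Z[q^{\pm1}]$ and $\Phi_N\in\Q(q)[x]$ has constant term $1$. By Theorem \ref{FirstOrder} the series $\Phi_N(qx)/\Phi_N(x)$ has coefficients in $\Z[s^{\pm1}]\cap\Q(q)=\Z[q^{\pm1}]$.

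Take a prime element of $\Z[q^{\pm1}]$ and extend its absolute value to a complete algebraically closed field. The series converges for $|x|<1$, and $|q|=1$. If $\Phi_N$ had a root $x_0$ with $|x_0|<1$, then $qx_0,q^2x_0,\ldots$ would be infinitely many further roots. So all roots have absolute value at least $1$, and the coefficients of $\Phi_N$ have absolute value at most $1$. This holds for every prime of the factorial ring $\Z[q^{\pm1}]$, and hence $\Phi_N\in\Z[q^{\pm1}][x]$.

Now $\kappa\Phi_N(1)=1$ shows that $\kappa=\pm q^{e(N)}$. The sign and $d$ are read from $L_N(x,1)=\Delta(x)^{1-N}$.
\qed

We write $(y;q)_n=(1-y)(1-yq)\cdots(1-yq^{n-1})$.

\begin{THM}\label{Main}
Let $K$ be a fibered knot of genus $g$. Then there are an integer $\ell$ and a series $\Phi(x,a,q)=\sum_{n\geq0}\gamma_n(a,q)x^n$, where $\gamma_0=1$ and $\gamma_n\in\Q(q)[a^{\pm1}]$, such that
$$
F_K(x,a,q)=(\eta x^g)^{N-1}q^{\ell N(N-1)/2}\,\Phi(x,a,q),\qquad a=q^N,
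$$
has the following properties.
\begin{enumerate}
\item[{\rm a)}] For every $N\in\Z$ the series $F_K(x,q^N,q)$ lies in $\Z[q^{\pm1}]((x))$, and on setting $q=e^h$ it becomes the expansion of $J_N(x,h)$ at $x=0$. In particular its value at $q=1$ is $\Delta(x)^{1-N}$.
\item[{\rm b)}] $F_K(x,q,q)=1$ and $F_K(x,1,q)=\Delta(x)$. For every $N\leq0$ the series $F_K(x,q^N,q)$ is the Links--Gould polynomial $L_N$.
\item[{\rm c)}] The coefficients of $\Phi(qx,a,q)/\Phi(x,a,q)$ lie in $\Z[a^{\pm1},q^{\pm1}]$, and so does $(q;q)_n\gamma_n$ for all $n$.
\item[{\rm d)}] Suppose that $b_0,\ldots,b_m\in\Z[x,a,q]$ satisfy $\sum_jb_j(q^r,a,q)P_{r+j}(a,q)=0$ for all $r\geq0$. Then $\sum_jb_j(x,a,q)F_K(q^jx,a,q)=0$; that is,
$$
\sum_jb_j(x,a,q)(a/q)^{gj}\,\Phi(q^jx,a,q)=0.
$$
\item[{\rm e)}] For every $N\in\Z$ the series $J_N$ is invariant under $x\mapsto q^{-N}x^{-1}$, so that its expansion at $x=\infty$ is given by $F_K(a^{-1}x^{-1},a,q)$ at $a=q^N$.
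\end{enumerate}
The integer $\ell$ and the series $\Phi$ are determined by part a) for $N\geq2$.
\end{THM}

\pf
Let $Y=\sum y_nx^n$ be as in Theorem \ref{FirstOrder}. For $N\leq0$ the value of $y_n$ at $\alpha=s^N$ is even in $s$. Taking $N$ of both parities we see that $y_n$ is even in $s$ and in $\alpha$. Thus $y_n\in\Z[a^{\pm1},q^{\pm1},(q-1)^{-1}]$. By Lemma \ref{Unit} the value of $y_0$ at $a=q^N$ is $q^{g(N-1)}$ for all $N\leq0$, so $y_0=(a/q)^g$. Define $\Phi$ by $\gamma_0=1$ and $y_0\Phi(qx)=Y\Phi(x)$, that is by
\begin{equation}\label{EqRec}
(q^n-1)\gamma_n=y_0^{-1}\sum_{j=1}^ny_j\gamma_{n-j}.
\end{equation}
For $N\leq0$ the polynomial $\Phi_N$ satisfies the same equation at $a=q^N$. Hence $\Phi(x,q^N,q)=\Phi_N$.

In particular $\gamma_n(q^N,q)\in\Z[q^{\pm1}]$ for $N\leq0$. As $\gamma_n$ is a Laurent polynomial in $a$, the sequence $N\mapsto\gamma_n(q^N,q)$ satisfies a linear recurrence whose characteristic polynomial is a product of factors $T-q^j$. This polynomial is monic over $\Z[q^{\pm1}]$, so $\gamma_n(q^N,q)\in\Z[q^{\pm1}]$ for all $N\in\Z$.

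Expand the $R_k$ at $x=0$. By Proposition \ref{LGMMR} and Lemma \ref{Unit}, for $N\leq0$ we have
\begin{equation}\label{EqLog}
(1-N)\log(\eta x^g\Delta(x))+\sum_{k\geq1}R_k(x,N)h^k=e(N)h+\log\Phi(x,e^{Nh},e^h).
\end{equation}
Thus $e(N)$ is the coefficient of $x^0$ in $R_1$. This is a polynomial in $N$ of degree at most two which vanishes at $0$ and $1$. Therefore $e(N)=\ell N(N-1)/2$, where $\ell=e(-1)\in\Z$. The coefficient of $x^nh^k$ on each side of (\ref{EqLog}) is now a polynomial in $N$. These polynomials agree for all $N\leq0$, so (\ref{EqLog}) holds identically in $N$. Exponentiating gives part a).

Part b) holds because $J_1=1$, $J_0=\Delta$ and $\Phi(x,q^N,q)=\Phi_N$ for $N\leq0$. For uniqueness, note that a Laurent polynomial in $q$ is determined by its expansion in $h$, and a Laurent polynomial in $a$ by infinitely many of its values.

To show part c), we use (\ref{EqR}) and (\ref{EqLog}). They show that the coefficient of $x^nh^k$ in $\log\Phi$ vanishes for $k<0$ and has degree at most $k+1$ in $N$. Passing to $\log(\Phi(qx)/\Phi(x))$ multiplies the coefficient of $x^n$ by $e^{nh}-1$. The result is a power series in $v=Nh$ and $h$. Hence $y_n(e^v,e^h)\in\Q[[v,h]]$, which means that $y_n$ has no pole along $q=1$. Thus $y_n\in\Z[a^{\pm1},q^{\pm1}]$, and the assertion about $\gamma_n$ follows from (\ref{EqRec}) by induction.

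As for part d), let $N\leq0$. The Laurent polynomial $\sum_jb_j(x,q^N,q)L_N(q^jx,q)$ vanishes at $x=q^r$ for all $r\geq0$ and so is zero. Therefore each coefficient of the displayed series vanishes at infinitely many values of $a$, and hence identically. Finally, the symmetry in Lemma \ref{Degrees} says that (\ref{EqR}) is invariant under $u\mapsto-u-Nh$, which gives part e).
\qed

Nonzero recursions as in part d) exist for every knot \cite{GLL}. Setting $q=1$ in one of them gives the polynomial $\sum_jb_j(x,a,1)y^j$, an $a$-deformed $A$-polynomial of $K$. For a fibered knot the theorem singles out one of its roots.

\begin{CO}
Let $K$ be a fibered knot of genus $g$. Then there is a series $y(x,a)\in\Z[a^{\pm1}][[x]]$ with $y(0,a)=a^g$ such that $\sum_jb_j(x,a,1)y(x,a)^j=0$ for every recursion as in part d) of Theorem \ref{Main}. Moreover $y(x,1)=1$ and
$$
\frac{\partial y}{\partial a}(x,1)=-\frac{x\Delta'(x)}{\Delta(x)}.
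$$
\end{CO}

\pf
Let $y$ be the value of $Y$ at $q=1$, which exists by part c). Divide the last equation of part d) by $\Phi$ and set $q=1$. For the remaining assertions, (\ref{EqLog}) shows that with $a=e^v$ and $q=e^h$ the series $\log Y$ is $(h-v)x\Delta'(x)/\Delta(x)$ plus terms of degree at least two in $v$ and $h$.
\qed

The corresponding formula for the augmentation polynomial is the subject of \cite{DE}. We close with a known case, which illustrates the normalizations; compare \cite{EGG}.

\begin{EX}
Let $K$ be the trefoil with $P_1=a(q+q^{-1})-a^2$. Then $g=1$, $\eta=1$, $\ell=0$ and
$$
\Phi=\sum_{k\geq0}(qx)^k\,\frac{(x;q^{-1})_k\,(a/q;q)_k}{(q;q)_k}.
$$
The sum terminates at $a=q^N$ when $N\leq1$, and at $a=1$ it is $1-x+x^2$. The series of Theorem \ref{FirstOrder} begins
$$
Y=\frac{a}{q}\left(1-(q-a)x+(q-a)(1+q-a)x^2+\cdots\right).
$$
\end{EX}

\end{document}
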